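# Deligne–Lusztig constructions for p-adic groups: the individual cohomology groups in every residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be an elliptic unramified maximal torus of a reductive group over a non-archimedean local field. For suitable Borel subgroups, which always exist, we compute each cohomology group of Lusztig's deep level Deligne–Lusztig variety in terms of a classical one. There is no hypothesis on the residue field or on the character of $T$. For a non-singular character the cohomology lies in one explicit degree and has explicit dimension. For division algebras, and for the pro-unipotent variety of any group, every Borel subgroup is allowed. For inner forms of $\mathrm{GL}_n$ the construction realizes the local Langlands and Jacquet–Langlands correspondences for all $p$ and $q$.

## 1. Introduction

### 1.1. The construction

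Let $k$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$. Let $k_n$ be its unramified extension of degree $n$, and let $\breve k$ be the completed maximal unramified extension, with Frobenius $F$.

Let $G$ be a connected reductive $k$-group with centre $Z_G$. Let $T$ be an elliptic maximal torus that splits over $\breve k$, with root system $\Phi$. Let $x$ be the unique $F$-fixed point of its apartment in the reduced building. Write $G_x\supset G_x^+$ for the parahoric subgroup of $G(\breve k)$ at $x$ and its pro-unipotent radical.

Fix a smooth character $\theta:T(k)\to\overline{\mathbb Q}_\ell^\times$, where $\ell\ne p$, and an integer $r\ge\operatorname{depth}\theta$. Then $\mathbb G=G_x/G_{x,r+}$ is a connected perfect algebraic group over $\mathbb F_q$. Let $R$ be its unipotent radical, and let $\Phi_x\subset\Phi$ be the root system of $\bar G=\mathbb G/R$. The image of $T(\breve k)_0$ is $\mathbb T=S\times\mathbb T^+$, where $S$ is a torus and $\mathbb T^+\subset R$. Put $\theta_0=\theta|_{S^F}$ and $\chi=\theta|_{\mathbb T^{+F}}$.

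A positive system $\Pi\subset\Phi$ determines a unipotent subgroup $U\subset\mathbb G$. With $L(g)=g^{-1}F(g)$, put
$$X=L^{-1}(U),\qquad X^+=X\cap R .$$
The group $\mathbb G^F\times\mathbb T^F$ acts on $X$ by left and right multiplication. For a smooth variety $Y$ write $H_i(Y)=H_c^{2\dim Y-i}(Y,\overline{\mathbb Q}_\ell)$, and similarly with coefficients. We have $T(k)=Z_G(k)T(k)_0$. Letting $Z_G(k)$ act through $\theta$, put
$$\pi_i(\theta)=\operatorname{c-Ind}_{Z_G(k)G_x^F}^{G(k)}H_i(X)[\theta].$$
For division algebras and the standard $\Pi$, this is the $\theta$-part of the homology of Lusztig's $p$-adic Deligne–Lusztig space [Lu, Bo1, C2]. Lusztig expected it to lie in one degree when $\theta$ is in general position.

### 1.2. Previous results

Chan [C1] proved this for quaternion algebras in positive characteristic and primitive $\theta$, and identified the representation. She later proved concentration for all division algebras, with the standard $\Pi$ [C2]. Chan and Ivanov [CI2] studied the other inner forms of $\mathrm{GL}_n$. For general $G$, the best results known to me are the following.

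* **Howe-factorizable $\theta$.** Howe factorizations need not exist when $p$ is small. When one exists, the Euler characteristic is described in [C3, Ni, CO, LN]. Ivanov and Nie [IN] compute the individual groups for suitable convex $\Pi$. Takaya [Ta] computes generic induction from a twisted Levi subgroup with a convex parabolic, including $p=2$.
* **The variety $X^+$.** Ivanov and Nie [IN] prove concentration in one degree if $p$ is not a torsion prime, and irreducibility if $\Pi$ is convex.
* **Arbitrary $p$ and $\theta$.** For convex $\Pi$, Liu, Nie and Yu [LNY1, LNY2] compute the self-intertwining of the Euler characteristic and obtain irreducible supercuspidal representations. They also reduce the cohomology complex to a subvariety of Yu type. Their main theorems concern virtual representations.

### 1.3. Results

Suppose $k_n$ splits $T$. For $\alpha\in\Phi$, let $r_\alpha\ge0$ be the depth of the character $\theta\circ\mathrm{Nm}_{k_n/k}\circ\alpha^\vee$ of $k_n^\times$. It is independent of $n$, and $r_\alpha=r_{-\alpha}=r_{F\alpha}$. Call $\theta$ *non-singular* if this character is nontrivial on the units for every $\alpha\in\Phi_x$. Put
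$$\Phi_\theta=\{\alpha\in\Phi_x:r_\alpha=0\},\qquad \Delta=\{\alpha\in\Pi:F\alpha\notin\Pi\},$$
$$d(\theta)=|\Delta\cap\Phi_x|+\sum_{\alpha\in\Delta}r_\alpha .$$

Call $\Pi$ *ample* if there are positive systems $P_0=\Pi,P_1,\dots,P_m=-\Pi$ with
$$P_{j+1}\subset F\Pi\cup FP_j,\qquad F\Pi\subset\Pi\cup P_{j+1}\qquad(0\le j<m).$$
Call $\Pi$ *admissible* if it is ample or if $\Phi_x=\emptyset$. Convex systems are ample (Lemma 2.2), and they exist for every $T$ [NTY]. For a division algebra every $\Pi$ is admissible.

Let $K\subset\mathbb G$ be generated by $\mathbb T$ and the root subgroups of level $r_\alpha/2$. Its image $\bar K$ in $\bar G$ is reductive with root system $\Phi_\theta$. Let $\bar X=\{g\in\bar K:L(g)\in\bar U\}$ be its classical Deligne–Lusztig variety, where $\bar U$ is the image of $U$.

**Theorem 1.** *There is a representation $\tilde\kappa$ of $K^F$, depending only on $(T,\chi)$, such that for every admissible $\Pi$ and every $i$,*
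$$H_i(X)[\theta]\cong\operatorname{Ind}_{K^F}^{\mathbb G^F}\Big(\tilde\kappa\otimes H_{i-d(\theta)+|\Delta\cap\Phi_\theta|}(\bar X)[\theta_0]\Big).$$
*If $\theta$ is non-singular, this vanishes for $i\neq d(\theta)$, and*
$$\dim H_{d(\theta)}(X)[\theta]=q^{\frac12\sum_{\alpha\in\Phi}r_\alpha}\,\frac{|\bar G^F|_{p'}}{|S^F|}.$$

Put $m_\alpha=r_\alpha-1$ for $\alpha\in\Phi_x\setminus\Phi_\theta$, and $m_\alpha=r_\alpha$ otherwise.

**Theorem 2.** *Let $\Pi$ be arbitrary. Then $H_i(X^+)[\chi]$ vanishes unless $i=\sum_{\alpha\in\Delta}m_\alpha$. In that degree it is an irreducible representation $\rho_\chi$ of $R^F$ of dimension $q^{\frac12\sum_{\alpha\in\Phi}m_\alpha}$, independent of $\Pi$. Distinct $\chi$ give non-isomorphic representations.*

Write $\mathcal R(\theta)=\sum_i(-1)^iH_i(X)[\theta]$. For non-singular $\theta$ write $\pi(\theta)=\pi_{d(\theta)}(\theta)$.

**Theorem 3.** *Let $(T,\theta,\Pi)$ and $(T',\theta',\Pi')$ be two triples as above, with $\Pi$ and $\Pi'$ admissible.*

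*(a) If $x=x'$, then $\langle\mathcal R(\theta),\mathcal R(\theta')\rangle_{G_x^F}$ is the number of $g\in T(k)_0\backslash G_x^F$ that carry $(T',\theta'|_{T'(k)_0})$ to $(T,\theta|_{T(k)_0})$.*

*(b) If $\theta$ and $\theta'$ are non-singular, then $\dim\operatorname{Hom}_{G(k)}(\pi(\theta),\pi(\theta'))$ is the number of $g\in T(k)\backslash G(k)$ that carry $(T',\theta')$ to $(T,\theta)$.*

*(c) If $\theta$ has trivial stabilizer in $N_{G(k)}(T)/T(k)$, then $\theta$ is non-singular and $\pi(\theta)$ is irreducible and supercuspidal. It is independent of $\Pi$ and determines $(T,\theta)$ up to conjugacy.*

**Corollary 4.** *Let $G(k)=\mathrm{GL}_m(D)$ be an inner form of $\mathrm{GL}_n$, and let $\theta$ be a character of $T(k)=k_n^\times$ with trivial Galois stabilizer. Let $\xi$ be the unramified character of $k_n^\times$ with value $(-1)^{n-1}$ on uniformizers. For admissible $\Pi$, we have $\pi_i(\theta)=0$ for $i\ne d(\theta)$. The representation $\pi_{d(\theta)}(\theta)$ corresponds to $\operatorname{Ind}_{W_{k_n}}^{W_k}(\xi\theta)$ under the local Langlands and Jacquet–Langlands correspondences.*

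For the standard $\Pi$ in the corollary, $d(\theta)=m-1+\sum_{\gamma\ne1}\operatorname{depth}(\theta/\theta^\gamma)$. Taking $n=2$, $m=1$ and $\theta$ primitive of level $h$ gives $d(\theta)=h-1$, and we recover the main theorem of [C1].

**What is new.** Theorem 1 removes Howe factorizability from the computation of the individual groups. It therefore proves concentration for all $p$ and $q$. Theorem 2 removes both the torsion hypothesis and convexity from the concentration and irreducibility statements of [IN], for $\overline{\mathbb Q}_\ell$-coefficients. For a single triple with $\Pi$ convex, the formulas and the irreducibility in Theorem 3 are due, for Euler characteristics, to [LNY2]. We give a different proof that also compares distinct triples. Theorem 1 is false without some condition on $\Pi$ (§9).

**Example.** Let $G=\mathrm{Sp}_4$ and $p=2$. Let $T(k)$ be the product of two copies of the norm-one group of $k_2$, with $x$ hyperspecial. Take $\theta=(\theta_1,\theta_2)$, where $\theta_1\ne\theta_2^{\pm1}$ have depth one and agree on principal units. Then $\Phi_\theta$ is the set of short roots. This set is not closed, so $\theta$ has no Howe factorization. Theorem 1 puts the homology in degree $6$, with dimension $q^2(q-1)^2(q^2+1)$.

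## 2. Preliminaries

Varieties are taken up to perfection, and Tate twists are omitted. Groups act on cohomology by push-forward. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ and write $\varphi^g(a)=\varphi(gag^{-1})$.

Since $T$ is elliptic, each $F$-orbit in $\Phi$ has sum zero. In particular, it meets every positive system.

Through §7, $n$ denotes a multiple of a fixed $n_0$ such that $k_{n_0}$ splits the tori considered and $q^{n_0}>3$. We write $\Gamma(n)=\Gamma^{F^n}$.

**Root subgroups.** Fix a Chevalley system $u_\alpha$ over $k_{n_0}$. The Moy–Prasad levels at $x$ of the elements $u_\alpha(y)$, $y\neq0$, form a coset $\Lambda_\alpha$ of $\mathbb Z$ in $\mathbb R$. We have $\Lambda_{-\alpha}=-\Lambda_\alpha$ and $\Lambda_{F\alpha}=\Lambda_\alpha$. Also $\Lambda_\alpha=\mathbb Z$ exactly when $\alpha\in\Phi_x$.

Let $U_{\alpha,a}$ and $\mathbb T_a$ be the images in $\mathbb G$ of the subgroups of level $\ge a$, and let $U_\alpha=U_{\alpha,0}$. For a positive system $P$ put $U_P=\prod_{\alpha\in P}U_\alpha$ and $B_P=\mathbb T^+U_P$. Thus $U=U_\Pi$, and we write $B=B_\Pi$. We use the following standard consequence of [CGP, Theorem 3.3.11].

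> **(Span)** A closed subgroup of $U_PR$ normalized by $S$ is directly spanned, in any order, by its intersections with $\mathbb T^+$ and with the $U_\alpha$. The latter intersections are connected.

**Shintani descent** [DM]. Let $\Gamma$ be a connected group over $\mathbb F_q$. The rule $\mathrm{Nm}(L(a))=F^n(a)a^{-1}$ gives a bijection from the $F$-conjugacy classes of $\Gamma(n)$ to the conjugacy classes of $\Gamma^F$. The map $f\mapsto f_n=f\circ\mathrm{Nm}$ on class functions is an isometry. It commutes with pullback along homomorphisms of connected groups. By adjunction it commutes with induction from connected subgroups.

For a linear character $\varphi$ of $\Gamma^F$, let $\mathcal L(\varphi)$ be the summand of $L_*\overline{\mathbb Q}_\ell$ on which $\Gamma^F$ acts by $\varphi^{-1}$. Its trace function on $\Gamma(n)$ is $\varphi_n$.

By Chebotarev's theorem, a rank-one local system on a smooth variety is determined by its trace functions. Call such a system on a group *multiplicative* if its trace functions are characters.

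**Lemma 2.1.** *Let $\mathcal M$ be a multiplicative local system on a connected unipotent group $C$. Either all its trace functions are trivial and $\mathcal M$ is constant, or none is trivial and $H_c^*(C,\mathcal M)=0$.*

*Proof.* The pullback of $\mathcal M$ under multiplication is $\mathcal M\boxtimes\mathcal M$. Pushing forward to one factor shows that $H_c^*(C,\mathcal M)\otimes\mathcal M$ is geometrically constant. So if the cohomology is nonzero, the trace functions are constant, hence trivial. Conversely, if one trace function is trivial, the cohomology is nonzero by the trace formula. ∎

Equalities between such characters therefore do not depend on $n$, and we often omit $n$ from them.

For $\alpha\in\Pi$ let $\nu(\alpha)$ be the least $i\geq 1$ with $F^{-i}\alpha\notin\Pi$. Convexity in the sense of [IN, LNY2] includes the condition $\nu(\alpha+\beta)\le\max(\nu(\alpha),\nu(\beta))$ for $\alpha,\beta,\alpha+\beta\in\Pi$.

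**Lemma 2.2.** *This condition implies that $\Pi$ is ample.*

*Proof.* Let $I_j=\{\alpha\in\Pi:\nu(\alpha)\le j\}$. Both $I_j$ and $\Pi\setminus I_j$ are closed, so $P_j=(\Pi\setminus I_j)\cup(-I_j)$ is a positive system. We have $P_0=\Pi$, and $P_j=-\Pi$ for large $j$.

The sets $\Pi\setminus I_{j+1}$ and $-I_1$ lie in $F\Pi$, and $I_{j+1}\setminus I_1\subset FI_j$. This gives the first inclusion. The second holds because $F\Pi\setminus\Pi=-I_1$. ∎

## 3. A chain of subgroups

The following inequality is due to Liu, Nie and Yu [LNY1, §3].

**Lemma 3.1.** *Let $\alpha,\beta$ be non-proportional roots. The commutator of elements of $U_\alpha$ and $U_\beta$ of levels $a,b\ge0$ is a product of elements of groups $U_\gamma$. Each factor has level $c\ge a+b+\mu$ for some $\mu\ge0$ such that*
$$r_\gamma\le2\mu\quad\text{or}\quad r_\gamma\le\mu+\max(r_\alpha,r_\beta).\tag{3.1}$$

*Proof.* Use Chevalley's formula, and let $\mu$ be the valuation of the structure constant of $\gamma=i\alpha+j\beta$. If $\gamma^\vee\in\mathbb Z_{(p)}\alpha^\vee+\mathbb Z_{(p)}\beta^\vee$, then $r_\gamma\le\max(r_\alpha,r_\beta)$.

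Otherwise, inspection of $B_2$ and $G_2$ shows that $p\gamma^\vee\in\mathbb Z\alpha^\vee+\mathbb Z\beta^\vee$ and that the constant is $\pm p$. If $k$ has characteristic $p$, the factor is absent. If $k$ has characteristic zero and $r_\gamma>2\mu$, then $(1+\mathfrak p^{r_\gamma-\mu})^p=1+\mathfrak p^{r_\gamma}$ in $k_n$. Hence $r_\gamma-\mu\le\max(r_\alpha,r_\beta)$. ∎

For opposite roots we use the identity
$$u_\alpha(y)u_{-\alpha}(z)u_\alpha(-y)=u_\alpha\Big(\frac{-y^2z}{1-yz}\Big)\,\alpha^\vee(1-yz)^{-1}\,u_{-\alpha}\Big(\frac z{1-yz}\Big).\tag{3.2}$$
If $u_\alpha(y)$ and $u_{-\alpha}(z)$ have levels $a\ge0$ and $b>0$, the factors on the right have levels at least $2a+b$, $a+b$ and $b$.

For real $s>0$ define two closed connected $F$-stable subgroups of $\mathbb G$.

* $K_s$ is generated by $\mathbb T$ and the elements of $U_\alpha$ of level $a\ge 0$ with $2a\ge r_\alpha$ or $a+s>r_\alpha$.
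* $N_s$ is generated by $\mathbb T_s$ and the elements of $U_\beta$ of level $b$ with $b\ge s$ and $2b>r_\beta$.

These groups change at finitely many $s$. We write $s+$ for $s+\varepsilon$ with $\varepsilon$ small. For $s>r$ we have $K_s=\mathbb G$ and $N_s=1$. For small $s$ we have $K_s=K$, and we put $N=N_s$. Put $J=K\cap R$ and $V=J/N$.

**Lemma 3.2.**

*(a) The groups $K_s$ and $N_s$ contain no root elements other than those listed, and $N_s\cap\mathbb T=\mathbb T_s$. The group $N_s$ is normal in $K_{s+}$. The quotient $N_s/N_{s+}$ is centralized by $K_{s+}\cap R$. It is the product of $\mathbb T_s/\mathbb T_{s+}$ and the lines $U_{\beta,s}/U_{\beta,s+}$ with $s\in\Lambda_\beta$ and $r_\beta<2s$.*

*(b) There is a unique character $\psi_n$ of $N(n)$ that extends $\chi_n$ and is trivial on root elements. It is $F$-invariant, and $K_s(n)$ fixes its restriction to $N_s(n)$.*

*(c) An element $g\in U_\alpha(n)$ lying in $K_{s+}\setminus K_s$ has level $r_\alpha-s<s$. On $N_s(n)$, the character $\psi_n^g/\psi_n$ is inflated from a nontrivial character of the line of $-\alpha$. As $g$ runs over the elements of that level, all nontrivial characters of this line occur.*

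*(d) The group $V$ is commutative. It is the product of the groups $V_\alpha=U_{\alpha,r_\alpha/2}/U_{\alpha,r_\alpha/2+}$ with $r_\alpha>0$. The pairing $\psi_n([\,\cdot,\cdot\,])$ is perfect on $V_\alpha(n)\times V_{-\alpha}(n)$ and trivial on all other pairs.*

*Proof.* We apply Lemma 3.1 three times.

* Suppose both elements are generators of $K_s$. If $r_\gamma\le2\mu$, then $2c\ge r_\gamma$. Otherwise we may assume $r_\gamma\le\mu+r_\alpha$. Then either $r_\gamma\le\mu+2a\le 2c$, or $r_\gamma<\mu+a+s\le c+s$. So every factor is a listed generator of $K_s$.
* Suppose the first is a generator of $K_{s+}$ and the second of $N_s$. Then $r_\alpha\le2a+b$ and $r_\beta<2b$. So (3.1) gives $r_\gamma<2c$, and every factor is a listed generator of $N_s$.
* Suppose $2a=r_\alpha>0$ and $2b=r_\beta>0$. Again $r_\gamma<2c$, so every factor is a root element of $N$.

Thus the level functions defining $K_s$ and $N_s$ are quasi-concave, and [BT, 6.4.9] applies. It gives the assertion about root elements. It also shows that the group generated by the root elements of $N_s(n)$ meets $\mathbb T$ in a subgroup generated by elements $\alpha^\vee(1+t)$, where $t$ has valuation $\ge s$ and $>r_\alpha$. This gives $N_s\cap\mathbb T=\mathbb T_s$ and the existence of $\psi_n$. Uniqueness gives $F$-invariance.

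The commutator of $\mathbb T_s$ with a root element of $K_{s+}$ of level $a$ has level at least $a+s$. It is therefore a root element of $N_s$.

It remains to consider opposite roots. By (3.2), conjugation by $u_\alpha(y)\in K_{s+}$ keeps $u_{-\alpha}(z)\in N_s$ inside $N_s$. It changes the value of $\psi_n$ by $\chi_n(\alpha^\vee(1-yz))^{-1}$. This is trivial if $a+b>r_\alpha$, which holds whenever $u_\alpha(y)\in K_s$. If $a+b=r_\alpha$, it is a perfect pairing of the two lines. The remaining assertions follow from this, (Span), and $[G_x^+,G_{x,s}]\subset G_{x,s+}$. ∎

In particular, $\bar K=K/J$ has the symmetric set of roots $\Phi_\theta$, so it is reductive. We put $V_\alpha=0$ when $r_\alpha=0$.

Let $\mathcal L$ be the pullback of $\mathcal L(\chi)$ under the projection $U_\Pi\mathbb TU_{-\Pi}\to\mathbb T^+$. Its trace functions on $N$ are the $\psi_n$. These are $F$-invariant characters, so $L^*\mathcal L$ is trivial on $N$. Hence $\mathcal L|_N\cong\mathcal L(\psi)$ for a character $\psi$ of $N^F$, and $\psi_n=\psi\circ\mathrm{Nm}$.

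**Lemma 3.3.** *The stabilizer $\Sigma_s$ of $\psi|_{N_s}$ in $K_{s+}$ is a closed $F$-stable subgroup containing $K_s$. For every $P$ we have $\Sigma_s\cap U_PR=K_s\cap U_PR$.*

*Proof.* Consider the local system on $K_{s+}\times N_s$ with trace function $\psi_n(gag^{-1})\psi_n(a)^{-1}$. By Lemma 2.1, $\Sigma_s$ is the set where its direct image with compact supports has nonzero stalk. So $\Sigma_s$ is a constructible subgroup, hence closed. Now apply (Span) and Lemma 3.2(c). ∎

By Lemma 3.2(d), $J(n)$ has a unique irreducible representation $\kappa_n$ above $\psi_n$, the Heisenberg representation. For each $P$, the vectors fixed by $(U_P\cap J)(n)$ form a line $l_P$.

For $v\in J^F\setminus N^F$, Lemma 2.1 and the trace formula give $\sum_{j\in J^F}\psi([v,j])=0$. So $J^F$ also has a unique irreducible representation $\kappa$ above $\psi$. Its dimension is $q^{\dim V/2}$. Put
$$\rho=\rho_\chi=\operatorname{Ind}_{J^F}^{R^F}\kappa,\qquad\rho_n=\operatorname{Ind}_{J(n)}^{R(n)}\kappa_n .$$

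**Lemma 3.4.** *The representations $\rho$ and $\rho_n$ are irreducible. For each $P$, the representation $\rho_n$ contains the character $\chi_n$ of $(B_P\cap R)(n)$. An element of $(U_PR)(n)$ that fixes the class of $\rho_n$ lies in $KR$.*

*Proof.* Induce in stages through the groups $K_s\cap R$. By Lemma 3.3, the stabilizer of $\psi|_{N_s}$ in $K_{s+}\cap R$ is $K_s\cap R$. So each stage is a Clifford correspondence and preserves irreducibility.

Suppose an element of $(K_{s+}\cap U_PR)(n)$ fixes the representation at stage $s+$. After multiplication by an element of $(K_{s+}\cap R)(n)$, it fixes $\psi|_{N_s}$. It then lies in $K_s$ and fixes the representation at stage $s$. Iterating gives the last assertion.

The second assertion follows from Mackey's formula and the existence of $l_P$. ∎

## 4. Reduction to $K$

For a subgroup $\Gamma\supset\mathbb T$ put $Y(\Gamma)=\Gamma\cap L^{-1}(B)$ and $M_i(\Gamma)=H_i(Y(\Gamma),L^*\mathcal L)$. The multiplication map $(X\cap\Gamma)\times\mathbb T^+\to Y(\Gamma)$ is the pullback of the Lang covering of $\mathbb T^+$. Hence
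$$M_i(\Gamma)=H_i(X\cap\Gamma)[\chi].$$

The next result is a geometric form of Clifford theory, in the spirit of [Bo2]. For convex $\Pi$, compare [IN] and [LNY2, §4].

**Proposition 4.1.** *Assume one of the following.*

1. *$\Pi$ is ample, $\Gamma=K_{s+}$ and $\Gamma'=K_s$.*
2. *$\Pi$ is arbitrary, $\Gamma=K_{s+}\cap SR$ and $\Gamma'=K_s\cap SR$.*

*Put $c=\sum_{\alpha\in\Delta}\dim\big((U_\alpha\cap\Gamma)/(U_\alpha\cap\Gamma')\big)$. Then, compatibly with the right action of $S^F$,*
$$M_i(\Gamma)[\psi|_{N_{s+}^F}]\cong\operatorname{Ind}_{\Gamma'^F}^{\Gamma^F}M_{i-2c}(\Gamma')[\psi|_{N_s^F}].$$

*Proof.* In this proof all subgroups are intersected with $\Gamma$. Write $A=N_s$, $\Sigma=\Sigma_s$ and $Y=Y(\Gamma)$. The left side is the sum of its $\varphi$-parts, where $\varphi=\psi\eta$ and $\eta$ is a character of $(A/N_{s+})^F$. Each $\mathcal L(\varphi)$ is multiplicative.

**Step 1: the support.** Let $\mathcal S_P$ be the set of $g\in\Gamma$ such that $\varphi^g=\psi$ on $A\cap B_P$.

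The fibre of $Y\to\Gamma/A$ through $g$ consists of the points $ag$, $a\in A$, with $L(a)\in g(A\cap B)g^{-1}$. The $\varphi$-part of its cohomology is therefore the cohomology of $A\cap B$ with coefficients in the multiplicative system with trace function $\psi_n/\varphi_n^g$. By Lemma 2.1 it vanishes unless $g\in\mathcal S_\Pi$.

**Step 2: if $g\in Y\cap\mathcal S_\Pi$, then $g=hu$ with $u\in U$ and $\varphi^h=\psi$.**

*Case 1.* The set $\mathcal S_P$ is stable under right multiplication by $\mathbb TU_P$, and $F\mathcal S_P=\mathcal S_{FP}$. If $P''\subset P\cup P'$, then $\mathcal S_P\cap\mathcal S_{P'}\subset\mathcal S_{P''}$.

We show by induction on $j$ that $gU$ meets $\mathcal S_{P_j}$. This holds for $j=0$. Suppose $gu\in\mathcal S_{P_j}$. Then
$$F(g)F(u)\in\mathcal S_{FP_j}\cap\mathcal S_{F\Pi}\subset\mathcal S_{P_{j+1}}.$$
Since $F\Pi\subset\Pi\cup P_{j+1}$, we can write $F(u)=u_1u_2$ with $u_1\in U$ and $u_2\in U_{P_{j+1}}$. Then $F(g)u_1$ lies in $gB\cap\mathcal S_{P_{j+1}}$, which completes the induction.

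So some $h\in gU$ lies in $\mathcal S_\Pi\cap\mathcal S_{-\Pi}$. This means $\varphi^h=\psi$.

*Case 2.* Translating by $S^F$, we may assume $g\in R$. By Lemma 3.2(a), $\delta(h)=\psi^h/\psi$ defines a homomorphism from $(\Gamma\cap R)(n)$ to the characters of $(A/N_{s+})(n)$. Moreover $\varphi^g/\psi=\delta(g)\eta_n$. By Lemma 3.2(c), $\delta(g)$ is trivial on the line of every root $\beta$ with $r_\beta\le s$.

Consider the roots $\beta$ with $r_\beta\le s$ on whose line $\eta_n$ is nontrivial. They form an $F$-stable set. This set is disjoint from $\Pi$, because $g\in\mathcal S_\Pi$. By ellipticity it is empty.

Thus $\varphi^g/\psi$ is supported on the lines of roots $\beta\in-\Pi$ with $r_\beta>s$. By Lemma 3.2(c), it equals $\delta(u)$ for some $u\in U\cap R$. Take $h=gu^{-1}$.

**Step 3: one can take $u$ in $U^\circ=U\cap F^{-1}U$.**

Put $b=L(g)$. Since $\varphi_n$ and $\psi_n$ are $F$-invariant, $L(h)=ubF(u)^{-1}$ lies in $\Sigma$. Write $F(u)=v_2v_1$ with $v_2\in FU\cap U_{-\Pi}$ and $v_1\in FU\cap U$. Then $\psi^{v_2}=\psi^{ubv_1^{-1}}$.

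The left side agrees with $\psi$ on $A\cap B_{-\Pi}$, and the right side agrees with $\psi$ on $A\cap B$. So $v_2\in\Sigma$. Replace $(h,u)$ by $(hF^{-1}(v_2),F^{-1}(v_1))$.

**Step 4: conclusion.** Now $L(h)\in B\cap\Sigma=B\cap\Gamma'$, by Lemma 3.3. By Lang's theorem $h\in\Gamma^F\Gamma'$. Thus only the $\Gamma^F$-conjugates of $\psi$ contribute, and the left side of the proposition is $\operatorname{Ind}_{\Sigma^F}^{\Gamma^F}M_i(\Gamma)[\psi|_{A^F}]$.

For $\varphi=\psi$, Steps 1–3 show that the $\psi$-part of $H_c^*(Y,L^*\mathcal L)$ equals that of $Y\cap\Sigma U^\circ$. This subset is locally closed and is a union of fibres of $Y\to\Gamma/A$. The multiplication map
$$Y(\Sigma)\times U^\circ\longrightarrow Y\cap\Sigma U^\circ$$
is a torsor under the connected unipotent group $\Gamma'\cap U^\circ$. The pullback of $L^*\mathcal L$ comes from the first factor. Comparing dimensions, $Y\cap\Sigma U^\circ$ has codimension $c$ in $Y$.

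Finally, $Y(\Sigma)=\Sigma^F\times^{\Gamma'^F}Y(\Gamma')$, again by Lang's theorem. The proposition follows. ∎

## 5. The Heisenberg step

We first extend the Heisenberg representation over a splitting field.

**Lemma 5.1.** *There is a unique extension $\tilde\kappa_n$ of $\kappa_n$ to $K(n)$ such that $S(n)$ and $(U_P\cap K)(n)$ act trivially on $l_P$ for every $P$. Its class is $F$-invariant.*

*Proof.* An invariant irreducible character of a normal subgroup extends if it extends to the preimage of each Sylow subgroup of the quotient [Is, 11.31]. For primes other than $p$ this holds by coprimality [Is, 8.16]. For $p$, the preimage is $((U\cap K)J)(n)$. An extension to it is induced from the character of $((U\cap K)N)(n)$ that extends $\psi_n$ trivially. So we may choose an extension of $\kappa_n$ to $K(n)$.

Let $e_P$ be the averaging projector onto $l_P$. The character of $\kappa_n$ vanishes off $N(n)$. If $u\in U_P\cap J$ and $u'\in U_{P'}\cap J$ satisfy $uu'\in N$, then $\psi_n(uu')=1$ by (Span). Hence $\operatorname{tr}(e_Pe_{P'})>0$. The projectors commute with $S(n)$, so $S(n)$ acts on all the lines $l_P$ by the same character $\epsilon$.

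For $\alpha\in P\cap\Phi_\theta$, the group $U_\alpha(n)$ acts on $l_P$ by an $S(n)$-invariant character. This character is trivial because $q^n>3$.

Given $\alpha\in\Phi_\theta$, choose $P$ in which $\alpha$ is simple. Since $V_{\pm\alpha}=0$, we have $l_P=l_{s_\alpha P}$. Both groups $U_{\pm\alpha}(n)$ fix this line pointwise, so $\epsilon\circ\alpha^\vee=1$.

Hence $\epsilon$ extends to a character of the split group $\bar K(n)$ that is trivial on root elements. Twisting by its inverse gives $\tilde\kappa_n$. Uniqueness holds because $S(n)$ and the root elements generate $\bar K(n)$. It implies $F$-invariance. ∎

**Proposition 5.2.** *Let $\Pi$ be arbitrary, and put $v=\sum_{\alpha\in\Delta}\dim V_\alpha$. There is an extension $\tilde\kappa$ of $\kappa$ to $K^F$ with the following properties.*

*(a) The $\psi$-part of the direct image with compact supports of $L^*\mathcal L$ under $Y(K)\to\bar X$ is the constant sheaf $\tilde\kappa$, in degree $2\dim(B\cap J)-v$. This identification is $K^F\times S^F$-equivariant, with the second factor acting trivially on $\tilde\kappa$.*

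*(b) For large $n$ there is a unitary operator $\mathsf F$ such that, for all $g\in K(n)$,*
$$\mathsf F\tilde\kappa_n(g)\mathsf F^{-1}=\tilde\kappa_n(Fg),\qquad\operatorname{tr}(\tilde\kappa_n(g)\mathsf F)=\operatorname{tr}\tilde\kappa(\mathrm{Nm}\,g).$$
*In particular, $\tilde\kappa$ does not depend on $\Pi$ or $r$.*

*Proof.* Put
$$B'=S(U\cap K)N,\qquad B''=B'\cap J,\qquad C=B''\cap F^{-1}B''.$$
The system $\mathcal L$ is multiplicative on $B'$; denote its trace function by $\psi'_n$. We have $C=(U\cap F^{-1}U\cap J)N$. Hence $\psi_n'\circ F=\psi'_n$ on $C(n)$, and
$$e:=\dim B''+\dim C=2\dim B''-v.$$

Let $Y'=\{g\in K:L(g)\in B'\}$, and let $Z$ be its image in $\bar K$. Then $Z$ is the Lang preimage of a Borel subgroup. It is a torsor under a connected group over a classical Deligne–Lusztig variety in the flag variety of $\bar K$. By ellipticity, $S$ lies in no proper $F$-stable parabolic subgroup. So that variety is irreducible [BR], and $Z$ is smooth and irreducible.

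Let $\mathcal F$ be the direct image with compact supports of $L^*\mathcal L$ under $Y'\to Z$. It is $K^F\times S$-equivariant.

**Step 1: comparison with $Y(K)$.** The system $L^*\mathcal L$ is constant along the cosets of $N$, so it descends to $N\backslash Y'$. By the computation in Step 1 of Proposition 4.1, $N^F$ acts on the descended system by $\psi$. Moreover, $N^F\backslash Y(K)$ is a $(B\cap N)$-torsor over the part of $N\backslash Y'$ above $\bar X$.

By the projection formula, the complex in (a) is therefore $\mathcal F|_{\bar X}[2\dim N-2\dim(B\cap N)]$. It suffices to show that $\mathcal F$ is a constant sheaf with stalk $\kappa$, placed in degree $e$.

**Step 2: a pairing.** Define $\mathcal F'$ in the same way from $\chi^{-1}$. By the Künneth formula, $(\mathcal F'\otimes\mathcal F)^{J^F}$ is a direct image from $J^F\backslash(Y'\times_ZY')$. Write a pair as $(g,gy)$ and put $b=L(g)$. The quotient becomes
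$$\{(z,b,y)\in Z\times B'\times J:\ \bar b=L(z),\ y^{-1}bF(y)\in B'\},$$
and the local system has trace function $\psi'_n(y^{-1}bF(y))\,\psi'_n(b)^{-1}$.

Fix $(z,y)$. The possible $b$, if there are any, form a coset of $B''$. Replacing $b$ by $cb$ multiplies the function by $\psi_n(y^{-1}cyc^{-1})$. By Lemmas 3.2(d) and 2.1, only $y\in B''$ contributes. For such $y$ the defining condition says $y\in C$, and the function equals $1$. Hence
$$(\mathcal F'\otimes\mathcal F)^{J^F}\cong\overline{\mathbb Q}_\ell[-2e].\tag{5.1}$$

Each fibre of $Y'\to Z$ is the product of $C$ with a smooth affine variety of dimension $v$, and the local system comes from the second factor. By Artin vanishing, $\mathcal F$ and $\mathcal F'$ lie in degrees $\ge e$. They are isotypic of types $\kappa$ and $\kappa^\vee$. So (5.1) gives
$$\mathcal F=\kappa\otimes\mathcal M[-e],\qquad\mathcal F'=\kappa^\vee\otimes\mathcal M'[-e],$$
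where $\mathcal M$ and $\mathcal M'$ are sheaves with one-dimensional stalks and $\mathcal M\otimes\mathcal M'\cong\overline{\mathbb Q}_\ell$.

**Step 3: traces.** Choose an operator $\mathsf F$ satisfying the first equation in (b). Let $g=L(a)\in K(n)$ and $\gamma=F^n(a)a^{-1}\in K^F$. Let $z\in Z$ satisfy $F^nz=\gamma z$.

The points of $K$ above $z$ that are fixed by $\gamma^{-1}F^n$ are the $ahj$ with $j\in J(n)$, for some fixed $h\in K(n)$. Put $g'=h^{-1}gF(h)$, so that $L(ahj)=j^{-1}g'F(j)$. On $(B'J)(n)$, the extension of $\psi'_n$ by zero is the matrix coefficient $y\mapsto\operatorname{tr}(\tilde\kappa_n(y)e_\Pi)$. The trace formula and Schur's lemma give
$$\begin{aligned}\operatorname{tr}(\gamma_*F^{n*}\mid\mathcal F_z)&=\sum_{j\in J(n)}\operatorname{tr}\big(\kappa_n(j)^{-1}\tilde\kappa_n(g')\mathsf F\kappa_n(j)\,\mathsf F^{-1}e_\Pi\big)\\&=\frac{|J(n)|}{\dim\kappa_n}\operatorname{tr}(\mathsf F^{-1}e_\Pi)\cdot\operatorname{tr}(\tilde\kappa_n(g)\mathsf F).\end{aligned}\tag{5.2}$$
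The right side does not depend on $z$.

**Step 4: constancy.** Let $\iota:O\to Z$ be a dense open set on which $\mathcal M$ is lisse. By (5.2) with $a=1$, the system $\mathcal M\boxtimes\mathcal M^{-1}$ on $O\times O$ has all trace functions equal to $1$. So $\mathcal M|_O$ is geometrically constant, and so is $\mathcal M'|_O$.

As $Z$ is smooth, we obtain maps $\mathcal M\to\iota_*\iota^*\mathcal M=\overline{\mathbb Q}_\ell$ and $\mathcal M'\to\overline{\mathbb Q}_\ell$. Their tensor product is a nonzero endomorphism of the constant sheaf on $Z$, hence an isomorphism. So both maps are isomorphisms on all stalks, and $\mathcal M$ is constant.

Put $\tilde\kappa=H^0(Z,\mathcal F[e])$. The connected group $S$, acting from the right, acts trivially on it. This proves (a).

The operator $F^{n*}$ acts on $\tilde\kappa$ by a nonzero scalar. For large $n$, every $\gamma\in K^F$ admits a point $z$ as in Step 3, by the Lang–Weil estimate. So (5.2) gives the trace identity in (b) after rescaling $\mathsf F$. The right side of that identity has mean square $1$. By Schur orthogonality, $\mathsf F$ is then unitary. ∎

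## 6. Proofs of Theorems 1 and 2

For an $F$-invariant function $c$ on $\Phi$, the sums over $\Pi$ and over $F^{-1}\Pi$ agree. Hence
$$\sum_{\alpha\in\Delta}c(\alpha)=\sum_{\alpha\in\Delta}c(-\alpha).\tag{6.1}$$

*Proof of Theorem 1.* If $\Phi_x=\emptyset$, then $\mathbb G=SR$. So Proposition 4.1 applies for every admissible $\Pi$. Iterate it from $s=r$ downwards, and then apply Proposition 5.2(a). This gives the stated isomorphism, with degree shift
$$\sum_{\alpha\in\Delta}\big(2c(\alpha)+\dim V_\alpha\big),\qquad c(\alpha)=|\Lambda_\alpha\cap[0,r_\alpha/2)|.$$
The map $a\mapsto r_\alpha-a$ shows that $c(-\alpha)=|\Lambda_\alpha\cap(r_\alpha/2,r_\alpha]|$. By (6.1), the shift equals
$$\sum_{\alpha\in\Delta,\ r_\alpha>0}|\Lambda_\alpha\cap[0,r_\alpha]|=d(\theta)-|\Delta\cap\Phi_\theta|.$$

If $\theta$ is non-singular, then $\theta_0$ is non-singular for $\bar K$. So $H_i(\bar X)[\theta_0]$ vanishes unless $i=|\Delta\cap\Phi_\theta|$; see [DL, 9.9], and [Ha] for arbitrary $q$. In that degree its dimension is $|\bar K^F|_{p'}/|S^F|$ by [DL, 7.1].

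We have $m_\alpha=|\Lambda_\alpha\cap(0,r_\alpha)|$. Counting levels as above gives
$$\dim\rho=q^{\dim R-\dim J+\frac12\dim V}=q^{\frac12\sum_{\alpha\in\Phi}m_\alpha}.$$
The $p$-part of $[\bar G^F:\bar K^F]$ is $q^{\frac12|\Phi_x\setminus\Phi_\theta|}$. The dimension formula follows. ∎

Put $\mathbf K=KR$. The representations $\tilde\rho=\operatorname{Ind}_{K^F}^{\mathbf K^F}\tilde\kappa$ and $\tilde\rho_n=\operatorname{Ind}_{K(n)}^{\mathbf K(n)}\tilde\kappa_n$ extend $\rho$ and $\rho_n$. Shintani descent commutes with induction, so they also satisfy Proposition 5.2(b).

Let primes refer to a second pair $(T',\theta')$. Let $\Gamma$ be a connected group over $\mathbb F_q$ with $F$-equivariant homomorphisms to $\mathbf K$ and $\mathbf K'$. By the Shintani isometry, $\dim\operatorname{Hom}_{\Gamma^F}(\tilde\rho,\tilde\rho')$ is the trace of the unitary operator $f\mapsto\mathsf F'f\mathsf F^{-1}$ on $\operatorname{Hom}_{\Gamma(n)}(\tilde\rho_n,\tilde\rho'_n)$. For large $n$ we conclude:

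> **(Descent)** If $\operatorname{Hom}_{\Gamma(n)}(\tilde\rho_n,\tilde\rho'_n)$ has dimension $0$ or $1$, then $\operatorname{Hom}_{\Gamma^F}(\tilde\rho,\tilde\rho')$ has the same dimension.

*Proof of Theorem 2.* We have $X\cap SR=X^+\times S^F$. Iterate case 2 of Proposition 4.1, and restrict Proposition 5.2(a) to $S^F\subset\bar X$. This shows that $H_*(X^+)[\chi]$ is $\rho$, placed in a single degree. The degree is computed as before, with $(0,r_\alpha/2)$ in place of $[0,r_\alpha/2)$. It equals $\sum_{\alpha\in\Delta}m_\alpha$. Irreducibility is Lemma 3.4.

Suppose $\rho_\chi\cong\rho_{\chi'}$. Then $\rho_n\cong\rho'_n$ by (Descent). This representation contains $\chi_n$ on $(B_\Pi\cap R)(n)$ and $\chi'_n$ on $(B_{-\Pi}\cap R)(n)$. These two subgroups have product $R(n)$ and intersection $\mathbb T^+(n)$. Mackey's formula gives $\chi_n=\chi'_n$, so $\chi=\chi'$. ∎

## 7. Proof of Theorem 3

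Write $y=x'$. We replace $\mathbf K$ and $\mathbf K'$ by their preimages in $G_x$ and $G_y$, and apply (Descent) modulo a deep congruence subgroup. Put $\Gamma=G_x^+\cap G_y^+$, and take $n$ large. The use of a single double coset in the next proof follows an idea of [Da, CMO].

**Lemma 7.1.** *If $\operatorname{Hom}_{\Gamma(n)}(\rho_n,\rho'_n)\ne0$, then this space is a line. In that case there is a pair $(T'',\chi'')$ over $k_n$ that is $\mathbf K(n)$-conjugate to $(T,\chi_n)$ and $\mathbf K'(n)$-conjugate to $(T',\chi'_n)$.*

*Proof.* All groups in this proof are groups of $k_n$-points. Choose a split maximal torus $T''$ whose apartment contains $x$ and $y$. Choose opposite maximal unipotent subgroups $\mathcal U,\mathcal V$ normalized by $T''$, such that $y-x$ is dominant for $\mathcal U$.

Write $\mathcal U_x=\mathcal U\cap G_x$ and $\mathcal U_x^+=\mathcal U\cap G_x^+$, and similarly for $\mathcal V$ and $y$. Then $\mathcal U_x\subset\mathcal U_y$ and $\mathcal V_y\subset\mathcal V_x$, and
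$$\Gamma=\mathcal U_x^+\,T''^+\,\mathcal V_y^+ .$$

By [BT, 6.4.9], $G_y=\mathcal V_y\mathcal U_yN_{G_y}(T'')$. After conjugating $(T'',\mathcal U,\mathcal V)$ by an element of $\mathcal V_y$, we may therefore assume that $T'$ is $\mathcal U_y$-conjugate to $T''$. Next use $G_x=\mathcal U_x\mathcal V_xN_{G_x}(T'')$ and conjugate by an element of $\mathcal U_x$. We obtain
$$T=vT''v^{-1},\quad T'=uT''u^{-1},\qquad v\in\mathcal V_x,\ u\in\mathcal U_y.$$
Both conjugations fix $x$ and $y$, so the earlier properties persist. Put $\chi_1=\chi_n^v$ and $\chi_2=(\chi'_n)^u$.

By Lemma 3.4, $\rho_n$ occurs in $\operatorname{Ind}_{T''^+\mathcal V_x^+}^{G_x^+}\chi_1$, and $\rho'_n$ occurs in $\operatorname{Ind}_{T''^+\mathcal U_y^+}^{G_y^+}\chi_2$. The restrictions of these induced representations to $\Gamma$ are
$$\operatorname{Ind}_{T''^+\mathcal V_y^+}^{\Gamma}\chi_1\qquad\text{and}\qquad\operatorname{Ind}_{T''^+\mathcal U_x^+}^{\Gamma}\chi_2 .$$
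There is only one double coset. So their intertwining number is $1$ if $\chi_1=\chi_2$, and $0$ otherwise. This proves the first assertion and gives $\chi_1=\chi_2=:\chi''$.

The common constituent contains the character $\chi''$ of $T''^+\mathcal U_x^+$. So $\rho_n$ contains $\chi''$ on both $T''^+\mathcal U_x^+$ and $T''^+\mathcal V_x^+$. By Lemma 3.4, so does $\rho_n^v$. By the same double coset argument, only one irreducible representation of $G_x^+$ has this property.

Hence $v$ fixes $\rho_n$, and $v\in\mathbf K$ by Lemma 3.4. Symmetrically, $u\in\mathbf K'$. ∎

*Proof of (a).* By Theorem 1,
$$\mathcal R(\theta)=\pm\operatorname{Ind}_{\mathbf K^F}^{G_x^F}\big(\tilde\rho\otimes R_S^{\bar K}(\theta_0)\big).$$
The sign does not depend on $\Pi$. Indeed, for an $F$-stable symmetric set $\Omega\subset\Phi$, the number $(-1)^{|\Delta\cap\Omega|}$ is the scalar by which $F$ acts on the polynomial $\prod_{\alpha\in\Omega\cap\Pi}\alpha$. Changing $\Pi$ changes this polynomial only by a sign.

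Apply Mackey's formula. An element $g\in G_x^F$ contributes only if ${}^g\rho'\cong\rho$. In that case ${}^g\rho'_n\cong\rho_n$ by (Descent). The group $\mathbf K$ and the representation $\tilde\rho_n$ are canonically attached to $(x,T,\chi_n)$. So Lemma 7.1 gives ${}^g\mathbf K'=\mathbf K$ and ${}^g\tilde\rho'_n\cong\tilde\rho_n$. By (Descent) again, ${}^g\tilde\rho'\cong\tilde\rho$.

The contribution of $g$ is therefore a scalar product of two classical Deligne–Lusztig characters of $\bar K^F$. By [DL, 6.8], the total is the number of $h\in S^F\backslash\bar G^F$ that carry $(S',\theta'_0)$ to $(S,\theta_0)$ and $\rho'$ to $\rho$.

By Lang's theorem, each $h$ carrying $S'$ to $S$ lifts to a unique element of $T(k)_0\backslash G_x^F$ carrying $T'$ to $T$. By Theorem 2, it carries $\rho'$ to $\rho$ exactly when it carries $\chi'$ to $\chi$. If such an element exists, the two signs agree. ∎

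*Proof of (b).* By Mackey's formula, the Hom space is a direct sum over double cosets of elements $g\in G(k)$. By (a) and a comparison of central characters, those with $gx'=x$ contribute the stated number.

The other terms decompose further, by Mackey's formula, into spaces attached to conjugate pairs. It thus suffices to prove that, for $x\ne y$,
$$\operatorname{Hom}_{(\mathbf K\cap\mathbf K')^F}(\tilde\rho\otimes\sigma,\tilde\rho'\otimes\sigma')=0.\tag{7.1}$$
Here $\sigma=\pm R_S^{\bar K}(\theta_0)$, which is a cuspidal representation [DL, 8.3], and $\sigma'$ is defined similarly. By (Descent) we may assume that the hypothesis of Lemma 7.1 holds. Then $T''(\breve k)_0\subset\mathbf K\cap\mathbf K'$.

The group $\Gamma_1=\mathbf K\cap G_y^+$ is $F$-stable, and it is connected by (Span). Its image $\mathcal N$ in $\bar K$ is generated by the root groups for $T''$ whose roots are positive on $y-x$. So $\mathcal N$ is the unipotent radical of an $F$-stable parabolic subgroup.

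We claim that $\mathcal N\ne1$. Otherwise $\mathbf K$, and hence $T(\breve k)_0$, fixes the points of the segment $[x,y]$ near $x$. The fixed set of $T(\breve k)_0$ is the apartment of $T$. These points are $F$-fixed, which contradicts the uniqueness of $x$.

The group $\Gamma_1(n)$ acts on the line $\operatorname{Hom}_{\Gamma(n)}(\rho_n,\rho'_n)$ through a character of $\mathcal N(n)$ that is invariant under $T''(k_n)_0$. This character is trivial because $q^n>3$.

Apply (Descent) to both $\Gamma$ and $\Gamma_1$. It shows that $\operatorname{Hom}_{\Gamma^F}(\rho,\rho')$ is a line on which $\Gamma_1^F$ acts trivially. The group $\Gamma_1^F$ also acts trivially on $\sigma'$, and it surjects onto $\mathcal N^F$. Since $\sigma^{\mathcal N^F}=0$, we obtain (7.1). ∎

*Proof of (c).* The reflections $s_\alpha$ with $\alpha\in\Phi_\theta$ fix $\chi_n$. So the rational Weyl group of $S$ in $\bar K$ fixes $\chi$, and $\theta_0$ is in general position for $\bar K$. By [DL, 5.18], $\theta_0$ is non-singular, and hence so is $\theta$.

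By (b), $\pi(\theta)$ has only scalar endomorphisms. It is compactly induced from an open subgroup that is compact modulo the centre. It is therefore irreducible and supercuspidal. The remaining assertions also follow from (b). ∎

## 8. Proof of Corollary 4

Here $n$ is the rank; we may assume $n\ge2$. Let $\pi^{\rm LL}(\theta)$ be the representation of $G(k)$ corresponding to $\operatorname{Ind}(\xi\theta)$. Call a unit of $k_n$ *very regular* if its residue generates $\mathbb F_{q^n}$ over $\mathbb F_q$. We use three known facts.

1. The $\pi^{\rm LL}(\theta)$ are exactly the discrete series representations fixed by an unramified twist of order $n$. The central character of $\pi^{\rm LL}(\theta)$ is $\theta|_{k^\times}$. Both statements follow from the standard compatibilities of the two correspondences.
2. On very regular elements, the character of $\pi^{\rm LL}(\theta)$ is $\pm\sum_\gamma\theta^\gamma$, with a constant sign. For $\mathrm{GL}_n$ this is due to Henniart [He]; see also [BW]. The Jacquet–Langlands character identity transfers it to $G$.
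3. If $\theta$ has depth zero, $\pi^{\rm LL}(\theta)$ is compactly induced from the cuspidal representation $\pm R_S^{\bar G}(\theta_0)$, extended by $\theta|_{k^\times}$ [BH].

The determinant is locally constant on $X$. Hence $\pi(\theta\cdot\omega\circ\mathrm{Nm})\cong\pi(\theta)\otimes(\omega\circ\mathrm{Nrd})$ for every character $\omega$ of $k^\times$. If $\chi$ is Galois invariant, then $\theta$ is such a twist of a depth-zero character, and fact 3 proves the corollary.

Assume now that the Galois stabilizer of $\chi$ has order $a\le n/2$. By Theorem 3(c), the twisting formula and fact 1, we have $\pi(\theta)=\pi^{\rm LL}(\theta')$ for some $\theta'$ that agrees with $\theta$ on $k^\times$.

A very regular element $t$ fixes only the point $x$ of the building over $k$. Its trace on $\mathcal R(\theta)$ is the sum of $\theta(wt)$ over the rational Weyl group of $S$ in $\bar G$ [CI1, Theorem 1.2]. The stabilizer of $x$ is $N_{G(k)}(T)G_x^F$. So the character of $\pi(\theta)$ at $t$ is $(-1)^{d(\theta)}\sum_\gamma\theta^\gamma(t)$.

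We finish with a variant of Henniart's counting argument. Compare this character with fact 2, and take the $\chi$-component under the principal units. The function
$$f=\sum_{\chi^\gamma=\chi}\theta_0^\gamma\ \pm\sum_{\chi'^\gamma=\chi}\theta_0'^{\gamma}$$
on $\mathbb F_{q^n}^\times$ then vanishes on every generator of the field extension.

Suppose $\theta'$ is not conjugate to $\theta$. Then $f$ is a signed sum of $b$ distinct characters, where $1\le b\le2a\le n$. Its mean square is $b$, and $|f|\le b$. So it is nonzero on a proportion at least $1/n$ of the group.

On the other hand, the proportion of non-generators is at most
$$\sum_{l\mid n,\ l\text{ prime}}\frac{2^{n/l}-1}{2^n-1}<\frac1n .$$
Indeed, each term is at most $1/(2^{n/2}+1)$, which suffices for $n\ne6$. For $n=6$ the sum is $10/63$. This contradiction proves the corollary. ∎

## 9. Some condition on $\Pi$ is necessary

Let $k=\mathbb F_q((\varpi))$ and $G=\operatorname{Res}_{k_6/k}\mathrm{GL}_3$, with $x$ hyperspecial. Choose $(T,\Pi)$ so that $\Pi$ and $F\Pi$ are in relative position $(s_1,s_1,s_1,s_2,s_2,s_2)$. The product is the Coxeter element $s_1s_2$, so $T$ is elliptic. Take $r=1$ and $\theta=1$. The formula of Theorem 1 would say that $R^F$ acts trivially on $H_*(X)[\theta]$.

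The classical variety parametrizes galleries of flags $(\mathcal B_1,\dots,\mathcal B_7)$ of the above type, with $\mathcal B_7=F^6\mathcal B_1$. Let $\varphi$ be the character of $R^F=\mathfrak{gl}_3(\mathbb F_{q^6})$ attached to the matrix $E_{13}$ by the trace form.

Apply Step 1 of Proposition 4.1. Up to a shift, the $\varphi$-part of $H_c^*(X)[\theta]$ is the constant-coefficient cohomology of the locus where $E_{13}$ lies in the nilradical of every $\mathcal B_i$.

This locus is nonempty. Take $\mathcal B_1=\mathcal B_4=\mathcal B_7$ to be the standard flag. Take $\mathcal B_2,\mathcal B_3$ to be two other points of its $s_1$-line, and $\mathcal B_5,\mathcal B_6$ two other points of its $s_2$-line. So the nontrivial character $\varphi$ occurs, and the formula fails for this $\Pi$.
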